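\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\WW}{\mathbb W}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sfh}{\mathsf h}
\newcommand{\sK}{\mathsf K}
\newcommand{\sR}{\mathsf R}
\newcommand{\sW}{\mathsf W}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Res}{Res}

\begin{document}
\title[The Airy sheet at the corners of a rectangle]{The law of the Airy sheet at the corners of a rectangle, via the duality between geodesics and interfaces}
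\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Airy sheet $\cS$ records the passage times of the directed landscape between two horizontal lines. It is an Airy$_2$ process in each variable, but exact formulas have not been available even for the joint law of two of its values in general position. We compute the joint law of the four values $\cS(x_i,y_j)$, $i,j\in\{1,2\}$, and in particular the two-point distribution of the sheet. When the four thresholds obey the quadrangle inequality, the distribution function is a Fredholm determinant multiplied by a Fredholm Pfaffian built from its resolvent. The other thresholds require one further integral. The proof replaces the geodesics from two sources by the competition interfaces dual to them. These interfaces can be solved exactly, and they contribute an average over a unitary group, which we evaluate as a Pfaffian.
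\end{abstract}
\maketitle

\section{Introduction}

The directed landscape $\mathcal L$ \cite{DOV22} is the scaling limit of the solvable models of last passage percolation (LPP) \cite{DV21}. It is assembled from independent copies of one random function, the Airy sheet
\[
\cS(x,y)=\mathcal L(x,0;y,1),
\]
much as Brownian motion is assembled from Gaussian increments. The sheet was predicted in \cite{CQR15} and constructed in \cite{DOV22} from a last passage problem in the Airy line ensemble. That construction characterises its law, but does not give a formula for it.

Several families of marginals are known. The KPZ fixed point formula of Matetski, Quastel and Remenik \cite{MQR21} gives the probability that $\cS(x,y)\le g(y)-f(x)$ for all $x,y$. As those authors point out, this does not determine the law of the sheet even on a $2\times2$ grid, since the thresholds $g(y_j)-f(x_i)$ span only a hyperplane in $\RR^4$. Shift invariance \cite{BGW22,Dau22} reduces passage times whose paths are forced to cross to the Airy$_2$ process. The multi-time formulas of \cite{JR21,Liu22} concern a single initial condition. Recently, covariances of heights have been related to coalescence probabilities of geodesics \cite{GQX26,Zha26}. The basic case that remains is that of two passage times lying side by side,
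\[
\big(\cS(x_1,y_1),\cS(x_2,y_2)\big),\qquad x_1<x_2,\quad y_1<y_2,
\]
whose geodesics may or may not meet. To our knowledge, no formula for the law of this pair was known. In this paper we obtain it, together with the full law on a $2\times2$ grid.

Our approach is related to the idea, developed by Bhatia \cite{Bha23} from the discrete duality of Pimentel \cite{Pim16}, that a question about geodesics can become easier when it is restated for the interfaces lying between them. In \cite{Bha23} this is used to compute fractal dimensions. We use interfaces for an exact computation, and we need only the interlacing of the two families of paths, not their equality in law. In an integer valued model, the difference between the passage times from two sources counts the competition interfaces that pass to one side of the endpoint, with one interface for each possible handicap between the sources (compare \cite{FP05,RV21}). A geodesic depends on the future of the environment, but an interface does not. The heights and the interfaces therefore form a Markov chain. To move a distance $d$ off the hyperplane of \cite{MQR21}, we have to follow exactly $d$ interfaces.

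We solve this chain by a nested Bethe ansatz. Without interfaces, our formula is a determinant of a known type \cite{Sch97,BF08,DW08,Joh10,JR22}. Nested formulas for the transition probabilities of multi-species exclusion processes appear in \cite{CS10,TW13,GMW23}, and our ansatz is modelled on them. What is new here is a formula for the distribution function, in which the interfaces enter through an average over the unitary group $U(d)$, and the evaluation of that average as a Pfaffian. The Pfaffian allows us to take the scaling limit, in which $d$ tends to infinity.

\section{Main results}

\subsection{The four corner law is a Fredholm Pfaffian}
Throughout, we fix $x_1<x_2$ and $y_1<y_2$ and write $\cS_{ij}=\cS(x_i,y_j)$. Let
\[
A_\xi(s)=e^{2\xi^3/3+\xi s}\Ai(s+\xi^2),\qquad p_\xi(s)=(4\pi\xi)^{-1/2}e^{-s^2/(4\xi)}.
\]
For $h\in\RR^4$, define a kernel $K=(K_{\alpha\beta}(u,u'))$, where $\alpha,\beta\in\{1,2,3,4\}$ and $u,u'\ge0$, by
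\begin{equation}\label{eq:K}
\begin{aligned}
K_{i,j+2}(u,u')&=A_{x_i-y_j}(h_{j+2}-h_i+u+u'),& K_{21}(u,u')&=p_{x_2-x_1}(h_2-h_1-u+u'),\\
K_{j+2,i}(u,u')&=A_{y_j-x_i}(h_{j+2}-h_i+u+u'),& K_{43}(u,u')&=p_{y_2-y_1}(h_4-h_3+u-u'),
\end{aligned}
\end{equation}
for $i,j\in\{1,2\}$. All other blocks are zero. The indices $1,2$ stand for the sources, and $3,4$ for the targets.

We shall see that $K$ is a Hilbert--Schmidt operator on $\cH=\bigoplus_{\alpha=1}^4L^2(\RR_+,e^{-2\alpha u}du)$, and that its Fredholm determinant
\[
F(h)=\det(I+K)
\]
is positive. Kernels are always taken with respect to Lebesgue measure. Let $R=K(I+K)^{-1}$, and for $\alpha,\beta\in\{2,4\}$ put
\begin{equation}\label{eq:W}
W_{\alpha\beta}(u,u')=\int_0^\infty\big(R_{\alpha2}(u,s)R_{\beta4}(u',s)-R_{\alpha4}(u,s)R_{\beta2}(u',s)\big)\,ds .
\end{equation}
This is an antisymmetric $2\times2$ matrix kernel. Its Fredholm Pfaffian on $[0,\delta]$ is
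\[
\Pf(J-W)_{[0,\delta]}=1+\sum_{k\ge1}\frac{(-1)^k}{k!}\int_{[0,\delta]^k}\Pf\big[W(u_i,u_j)\big]_{i,j=1}^k\,du_1\cdots du_k .
\]

\begin{theorem}\label{thm:four}
Let $a_{11},a_{12},a_{21},a_{22}\in\RR$ satisfy $\delta:=a_{11}+a_{22}-a_{12}-a_{21}\ge0$. Then, with $h=(0,\,a_{11}-a_{21},\,a_{11},\,a_{12})$,
\[
\PP\big(\cS_{ij}\le a_{ij}\text{ for }i,j\in\{1,2\}\big)=F(h)\,\Pf(J-W)_{[0,\delta]} .
\]
\end{theorem}

When $\delta=0$, the Pfaffian equals $1$ and we are on the hyperplane covered by \cite{MQR21}.

\subsection{The two-point distribution and the remaining thresholds}
For $a,b,s\in\RR$, define
\[
\varrho_{a,b}(s)=\Big(F(h)\,W_{24}(0,0)-\frac{\partial F}{\partial h_2}(h)\Big)\Big|_{h=(0,\,s-b,\,a,\,s)} .
\]

\begin{theorem}\label{thm:two}
The function $\varrho_{a,b}$ is continuous and non-negative, and
\[
\PP\big(\cS(x_1,y_1)\le a,\ \cS(x_2,y_2)\le b\big)=\int_\RR\varrho_{a,b}(s)\,ds .
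\]
Further, if $\delta=a_{11}+a_{22}-a_{12}-a_{21}<0$, then
\[
\PP\big(\cS_{ij}\le a_{ij}\text{ for }i,j\in\{1,2\}\big)=F(0,\,a_{12}-a_{22},\,a_{11},\,a_{12})+\int_{a_{12}+\delta}^{a_{12}}\varrho_{a_{11},a_{22}}(s)\,ds .
\]
\end{theorem}

Together, the two theorems give the distribution function of $(\cS_{ij})$ on all of $\RR^4$. Any two points of the plane are corners of a rectangle with sides parallel to the axes, so every two-point marginal of the sheet is covered. We do not treat grids larger than $2\times2$.

Section \ref{sec:exact} solves the interface chain. Section \ref{sec:pf} turns the solution into a finite Pfaffian, and Section \ref{sec:limit} takes the limit.

\medskip
\noindent\textbf{Notational comments.} Vectors are compared coordinate by coordinate. We write $\mathbf e_i$ for the $i$th unit vector and $\one_{>m}=\sum_{i>m}\mathbf e_i$. A triangular matrix with ones on the diagonal is called unitriangular. The letter $J$ denotes a block diagonal matrix with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.

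\section{The exact solution of the interface chain}\label{sec:exact}

\subsection{Required results from the literature}
We need two basic properties of the sheet.

\begin{proposition}[\cite{DOV22}]\label{prop:sheet}
The variable $\cS(x,y)+(x-y)^2$ has the GUE Tracy--Widom law, whose distribution function is continuous and positive. Almost surely, $\cS_{12}+\cS_{21}\le\cS_{11}+\cS_{22}$.
\end{proposition}

Our discrete model is LPP across Poisson lines. Let $(\Pi_k)_{k\in\ZZ}$ be independent Poisson counting processes of rate one. For $i\le j$, set
\[
L_t(i,j)=\max_{0=t_{i-1}\le t_i\le\dots\le t_j=t}\ \sum_{k=i}^j\big(\Pi_k(t_k)-\Pi_k(t_{k-1})\big).
\]

\begin{proposition}[{\cite[Theorem 1.7]{DV21}}]\label{prop:DV}
Let $\eps=(4N)^{-1/3}$ and $[x]=\lfloor x\eps^{-2}\rfloor$. As $N\to\infty$, the finite dimensional distributions of
\[
\cS_N(x,y)=\eps\big(L_N([x],N+[y])-3N-[y]+[x]\big)
\]
converge to those of $\cS$.
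\end{proposition}

The convergence in \cite{DV21} is to the directed landscape, locally uniformly in all four coordinates. The endpoints may therefore be displaced across the lines, as here, as well as along them.

We also use de Bruijn's identity \cite{Bru55}. If $\mathfrak a,\mathfrak b$ are bounded measurable functions with values in $\mathbb C^{2d}$ and $\nu$ is a complex measure, then
\begin{equation}\label{eq:deB}
\frac1{d!}\int\det\big[\mathfrak a(v_1),\mathfrak b(v_1),\dots,\mathfrak a(v_d),\mathfrak b(v_d)\big]\,d\nu^{\otimes d}=\Pf\Big[\int(\mathfrak a_i\mathfrak b_j-\mathfrak b_i\mathfrak a_j)\,d\nu\Big]_{i,j=1}^{2d}.
\end{equation}

Finally, we recall some facts about the regularised determinant $\det_2(I+K)$ \cite[Chapter 9]{Sim05}. It is an analytic function of the Hilbert--Schmidt operator $K$, and it is non-zero exactly when $I+K$ is invertible. It is given by the Fredholm series with the diagonal entries replaced by zero. The kernel \eqref{eq:K} and its discrete versions have vanishing diagonal blocks, so for them $\det_2$ is the usual Fredholm determinant.

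\subsection{From geodesics to interfaces}
We work with the lines $1,\dots,n$. Let $\WW=\{\sx\in\ZZ^n:\sx_1\le\dots\le\sx_n\}$, and for $\sx\in\WW$ define
\[
X^{\sx}_j(t)=\max_{i\le j}\big(\sx_i+L_t(i,j)\big).
\]
This is a Markov chain on $\WW$ started from $\sx$. When $\Pi_i$ jumps, $X_j$ is replaced by $\max(X_j,X_i+1)$ for every $j\ge i$.

Fix an integer $d\ge0$. A \emph{state} is a pair $(\sx,\eta)$ with $\sx\in\WW$ and $\eta\in\{0,\dots,d\}^n$ non-decreasing. Its \emph{interfaces} are the numbers
\[
\ell_r=\#\{i:\eta_i<r\},\qquad 1\le r\le d .
\]
Thus $\eta_i$ is the number of interfaces with $\ell_r<i$.

To explain the name, start from $\eta=d\one_{>\ell}$. Then $X^{\sx+\eta}_j(t)-X^{\sx}_j(t)\ge r$ exactly when, for the initial condition $\sx+(d-r)\one_{>\ell}$, some geodesic ending on line $j$ at time $t$ starts on a line above $\ell$. So the $r$th interface is the dual path which separates these endpoints from the others.

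\begin{lemma}\label{lem:chain}
The pair $(X^{\sx},X^{\sx+\eta}-X^{\sx})$ is a Markov chain on the set of states. When $\Pi_i$ jumps, $\sx_i$ is first raised by one. Then the following move is made for $k=i,i+1,\dots$, for as long as $k<n$ and $\sx_k=\sx_{k+1}+1$:
\begin{equation}\label{eq:move}
\sx_{k+1}\mapsto\sx_{k+1}+1,\qquad\eta_{k+1}\mapsto\max(\eta_{k+1}-1,\eta_k).
\end{equation}
\end{lemma}

\begin{proof}
In both $\sx$ and $\sx+\eta$, coordinate $i$ is raised by one, and each later coordinate in turn is replaced by the maximum of itself and its predecessor. If $\sx_k\le\sx_{k+1}$, nothing further changes in either vector, because $\eta_k\le\eta_{k+1}$. Otherwise $\sx_k=\sx_{k+1}+1$, and the new values of coordinate $k+1$ are $\sx_{k+1}+1$ and $\sx_{k+1}+\max(\eta_{k+1},\eta_k+1)$. This is \eqref{eq:move}, and it keeps $\eta$ non-decreasing.
\end{proof}

\subsection{Solving the backward equation}
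Let $z$ be a complex variable and $\zeta=1-1/z$. For $\phi$ meromorphic near $z=0$, write
\[
\langle\phi\rangle=\Res_{z=0}\frac{\phi}{z(1-z)} .
\]
Each interface receives a variable $v_r$. Put
\[
b_r=\frac{1-zv_r}{1-v_r},\qquad B_k=b_1\cdots b_k,\qquad V=\prod_{1\le r<s\le d}\Big(1-\frac{v_s}{v_r}\Big).
\]
Let $\CT$ denote the average over the torus $|v_1|=\dots=|v_d|=2$.

\begin{proposition}\label{prop:nested}
Fix $\sy\in\WW$ and $1\le m\le n$. For every state $(\sx,\eta)$ and every $t\ge0$,
\begin{equation}\label{eq:nested}
\PP\big(X^{\sx}(t)\le\sy,\ X^{\sx+\eta}(t)\le\sy+d\one_{>m}\big)=\CT\big[V\det M\big],
\end{equation}
where $M$ is the $n\times n$ matrix
\[
M_{ij}=\Big\langle\zeta^{-i}z^{\sx_i}B_{\eta_i}\cdot\zeta^jz^{-\sy_j}e^{t(z-1)}B_d^{-\one\{j>m\}}\Big\rangle .
\]
\end{proposition}

\begin{proof}
Call the right side $U_t(\sx,\eta)$. It is defined for every $\sx\in\ZZ^n$. We refer to $\zeta^{-i}z^{\sx_i}B_{\eta_i}$ as the $i$th row function.

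\emph{Step 1: the backward equation.} Differentiating row by row gives
\begin{equation}\label{eq:free}
\partial_tU_t(\sx,\eta)=\sum_{i=1}^n\big(U_t(\sx+\mathbf e_i,\eta)-U_t(\sx,\eta)\big).
\end{equation}
We claim that the move \eqref{eq:move} does not change $U_t$ when $\sx_k=\sx_{k+1}+1$.

Put $c=\zeta^{-k-1}z^{\sx_{k+1}}B_{\eta_k}$ and $T=\{\eta_k+1,\dots,\eta_{k+1}\}$. Since $\zeta z=z-1$, the row functions $k$ and $k+1$ are $c(z-1)$ and $c\prod_{r\in T}b_r$. If $T$ is empty, the move adds the former to the latter, and the determinant is unchanged.

Otherwise let $T'=T\setminus\{\max T\}$. Since $z-b_r=(z-1)/(1-v_r)$, the move increases row function $k+1$ by
\[
\frac{c\,(z-1)}{\prod_{r\in T}(1-v_r)}\sum_{T''\subseteq T'}(-z)^{|T''|}\prod_{r\in T''}v_r .
\]
The term $T''=\emptyset$ is a multiple of row function $k$, so it contributes nothing. For $T''\ne\emptyset$, let $s=\max T''$. Then $s,s+1\in T$, and every other factor in the determinant is symmetric in $v_s,v_{s+1}$. On the other hand,
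\[
V\prod_{r\in T''}v_r=\prod_{r<r'}(v_r-v_{r'})\prod_{r=1}^dv_r^{\,r-d+\one\{r\in T''\}}
\]
is antisymmetric in $v_s,v_{s+1}$. So this term has average zero, which proves the claim. By Lemma \ref{lem:chain} and \eqref{eq:free}, $U_t$ solves the backward equation of the chain.

\emph{Step 2: $U_t(\sx,\eta)=0$ for states with $\sx\not\le\sy$.} Suppose that $\sx_k>\sy_k$. For $j\le k\le i$, the function inside the bracket defining $M_{ij}$ vanishes at $z=0$, so $M_{ij}=0$. This zero block has $n-k+1$ rows and $k$ columns. Hence $\det M=0$.

\emph{Step 3: the initial condition.} Let $t=0$ and $\sx\le\sy$. Take the factors $1-v_r$ out of the rows and columns. This gives
\begin{equation}\label{eq:poly}
\det M=\prod_{r=1}^d(1-v_r)^{\ell_r-m}\det\widehat M,
\end{equation}
where the entries of $\widehat M$ are polynomials in $v_1,\dots,v_d$.

Consider an entry with $j>i$ and $j>m$. The rational function whose residue defines it has no pole at $z=1$, and it is $O(z^{-2})$ at infinity. Summing the residues at the points $1/v_r$ gives
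\begin{equation}\label{eq:res}
\widehat M_{ij}=-\sum_{r>\eta_i}\frac{v_r^{\,\sy_j-\sx_i+1}(1-v_r)^{j-i-1}}{\prod_{s>\eta_i,\,s\ne r}(1-v_s/v_r)} .
\end{equation}
The quotient of $V$ by the $r$th denominator is a Laurent polynomial with no negative powers of $v_r$. Indeed, the factors with $s>r$ cancel, and each $s$ with $\eta_i<s<r$ leaves the factor $-v_r/v_s$. Also, $r>\eta_i$ means that $i\le\ell_r$, so $j-i-1\ge m-\ell_r$. The $r$th numerator therefore cancels the pole of \eqref{eq:poly} at $v_r=1$.

It follows that any term in the permutation expansion of $V\det M$ which contains this entry is a sum over $r$, whose $r$th summand is a polynomial in $v_r$ vanishing at $v_r=0$. Such a term has average zero. The remaining permutations fix $m+1,\dots,n$, and so
\[
U_0=\CT\Big[V\,\det(M_{ij})_{i,j\le m}\prod_{i>m}M_{ii}\Big].
\]

The last product is a polynomial in the $v_r$ with $r>\eta_m$, and it equals $1$ when these variables vanish. The $m\times m$ determinant does not involve them. Since $V$ is a polynomial in its last variable, averaging over $v_d,v_{d-1},\dots,v_{\eta_m+1}$, in this order, sets each of them to $0$.

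What remains is analytic in its first variable on $1<|v_1|\le\infty$. Averaging over $v_1,v_2,\dots,v_{\eta_m}$, in this order, therefore sets each of them to $\infty$, which turns $b_r$ into $z$. Thus
\[
U_0=\det\big(\langle\zeta^{j-i}z^{\sx_i+\eta_i-\sy_j}\rangle\big)_{i,j\le m}.
\]
If $\sx_k+\eta_k>\sy_k$ for some $k\le m$, this vanishes as in Step 2. Otherwise the diagonal entries equal $1$, and the entries with $j>i$ vanish by the residue argument above. So $U_0$ is the indicator that $\sx+\eta\le\sy+d\one_{>m}$, as required.

\emph{Step 4: uniqueness.} Both sides of \eqref{eq:nested} solve the backward equation and vanish unless $\sx\le\sy$. The component $\sx$ of the chain only increases. For each $\sx^0$, the two sides therefore solve the same finite linear system on the states with $\sx^0\le\sx\le\sy$. They agree at $t=0$, so they are equal.
\end{proof}

\section{From the unitary average to a Pfaffian}\label{sec:pf}

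\subsection{Two sources and two targets}
Fix $1\le\ell<m<n$ and integers $\sfh_1,\dots,\sfh_4$ with $\sfh_1\le\sfh_2-d$ and $\sfh_3\le\sfh_4$. Let $P_d$ be the probability that
\begin{equation}\label{eq:event}
\begin{aligned}
L_t(1,m)&\le\sfh_3-\sfh_1,&\qquad L_t(1,n)&\le\sfh_4-\sfh_1,\\
L_t(\ell+1,m)&\le\sfh_3-\sfh_2,& L_t(\ell+1,n)&\le\sfh_4-\sfh_2+d .
\end{aligned}
\end{equation}
The value $L_t(i,j)$ increases with the interval $[i,j]$. So \eqref{eq:event} is the event in \eqref{eq:nested} for $\eta=d\one_{>\ell}$ and
\[
\sx_i=\begin{cases}\sfh_1,&i\le\ell,\\ \sfh_2-d,&i>\ell,\end{cases}\qquad\sy_j=\begin{cases}\sfh_3,&j\le m,\\ \sfh_4,&j>m.\end{cases}
\]

From now on we use $\zeta$ as the variable, so that $z=1/(1-\zeta)$. Then $\langle\phi\rangle=\oint\phi\,\frac{d\zeta}{2\pi\ii\zeta}$ over a large counterclockwise circle. For $c\in\{0,1\}$, put $\langle\phi\rangle_c=\Res_{\zeta=c}(\phi/\zeta)$. If $\phi$ is analytic on $\mathbb C\setminus\{0,1\}$, then $\langle\phi\rangle=\langle\phi\rangle_0+\langle\phi\rangle_1$. Define
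\[
g_1=z^{\sfh_1},\qquad g_2=z^{\sfh_2},\qquad g_3=z^{\sfh_3}e^{-t(z-1)},\qquad g_4=z^{\sfh_4}e^{-t(z-1)} .
\]
These are power series in $\zeta$ with constant term $1$. Let
\[
\phi_i=\begin{cases}\zeta^{-i}g_1,&i\le\ell,\\ \zeta^{-i}g_2,&i>\ell,\end{cases}\qquad\psi_j=\begin{cases}\zeta^j/g_3,&j\le m,\\ \zeta^j/g_4,&j>m.\end{cases}
\]
With $\omega_r=1-v_r$ and $Q=\prod_r(1-\zeta/\omega_r)$, we have $B_d=z^dQ$. The determinant in \eqref{eq:nested} becomes
\[
\tau(v)=\det\Big\langle\phi_iQ^{\one\{i>\ell\}}\,\psi_j(z^dQ)^{-\one\{j>m\}}\Big\rangle_{i,j=1}^n .
\]
This is symmetric in $v$, so we may symmetrise $V$. We obtain
\begin{equation}\label{eq:CUE}P_d=\frac1{d!}\oint_{|v_s|=2}\tau(v)\,\det\big(v_s^{\,r-1}\big)_{r,s=1}^d\,\det\big(v_s^{-r}\big)_{r,s=1}^d\prod_{s=1}^d\frac{dv_s}{2\pi\ii}.
\end{equation}
This is the mean of $\tau$ when $v/2$ is the spectrum of a Haar distributed element of $U(d)$.

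We next define the discrete version of $K$. Its indices are the pairs $(\alpha,k)$ with $k\in I_\alpha$, where
\[
I_1=I_4=\{1,\dots,n\},\qquad I_2=\{\ell+1,\dots,n\},\qquad I_3=\{1,\dots,m\}.
\]
With $f_{\alpha,k}=\zeta^{-k}g_\alpha$, set
\begin{equation}\label{eq:Kdis}
\sK(\alpha,k;\beta,k')=\begin{cases}\langle f_{\alpha,k}/f_{\beta,k'}\rangle_0,&\alpha>\beta,\\ -\langle f_{\alpha,k}/f_{\beta,k'}\rangle_1,&\alpha\le2<\beta,\\ 0,&\text{otherwise.}\end{cases}
\end{equation}
We shall repeatedly use that $\langle f_{\alpha,k}/f_{\beta,k'}\rangle_0$ equals $0$ for $k<k'$ and $1$ for $k=k'$. For $\alpha=\beta$ it equals $\one\{k=k'\}$. So this bracket gives all the entries of $I+\sK$ with $\alpha\ge\beta$.

\begin{lemma}\label{lem:base}
We have $P_0=\det\big(\langle\phi_i\psi_j\rangle\big)_{i,j=1}^n=\det(I+\sK)$.
\end{lemma}

\begin{proof}
The first equality is Proposition \ref{prop:nested} with $d=0$. For the second, note that in the brackets $\langle\cdot\rangle_0$ a column function $1/f_{\beta,k'}$ matters only modulo $\zeta^{n+1}$. Likewise, a row function matters only through its principal part at $0$.

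By unitriangular operations on the columns $(1,k')$ with $k'>\ell$, replace their functions by $1/f_{2,k'}$, and then subtract the columns $(2,k')$. The resulting columns are supported on the rows $(1,k)$ with $k>\ell$, where they form a unitriangular block. We may therefore delete the indices $(1,k)$ with $k>\ell$. The same argument, applied to the rows $(4,k)$ and $(3,k)$, deletes the indices $(4,k)$ with $k\le m$.

There remain $n$ source indices and $n$ target indices. Every entry outside the source-to-target block is now of the form $\langle f_{\alpha,k}/f_{\beta,k'}\rangle_0$. By unitriangular operations, replace the source column functions by $\psi_1,\dots,\psi_n$ and the target row functions by $\phi_1,\dots,\phi_n$. With $M^c=(\langle\phi_i\psi_j\rangle_c)_{i,j}$, we get
\[
\det(I+\sK)=\det\begin{pmatrix}M^0&-M^1\\M^0&M^0\end{pmatrix}=\det M^0\cdot\det(M^0+M^1).
\]
Since $M^0$ is unitriangular, the lemma follows.
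\end{proof}

\subsection{Evaluating the average}
For $1\le r\le d$, introduce the additional row functions
\[
e_{2,r}=\zeta^{-\ell}z^{1-r}g_2,\qquad e_{4,r}=\zeta^{-n}z^rg_4 .
\]
For $\alpha\in\{2,4\}$, let $\sK_{\alpha,r}$ be the row vector given by \eqref{eq:Kdis} with $e_{\alpha,r}$ in place of $f_{\alpha,k}$. Assuming that $P_0>0$, put $\sR_{\alpha,r}=\sK_{\alpha,r}(I+\sK)^{-1}$ and
\[
\sW_{\alpha\beta}(r,r')=\sum_{k=1}^{n-\ell}\Big(\sR_{\alpha,r}(2,\ell+k)\,\sR_{\beta,r'}(4,n+1-k)-\sR_{\alpha,r}(4,n+1-k)\,\sR_{\beta,r'}(2,\ell+k)\Big).
\]
We view $\sW$ as a $2d\times2d$ matrix, with the indices $(\alpha,r)$ in the order $(2,1),(4,1),(2,2),(4,2),\dots$.

\begin{proposition}\label{prop:pf}
If $P_0>0$, then $P_d=\det(I+\sK)\,\Pf(J-\sW)$.
\end{proposition}

\begin{proof}
\emph{Step 1: absorbing the Vandermonde determinants.} Take the $v_s$ distinct, and let
\[
\chi_s=\frac{\zeta^{n+1}}{(\omega_s-\zeta)\,g_4}.
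\]
Form a square matrix $\mathbb M$ with the following rows and columns, where $\lambda_r$ and $E_s$ are just labels:
\[
\text{rows: }\ \phi_1,\dots,\phi_n;\ e_{2,1},\dots,e_{2,d};\ \lambda_1,\dots,\lambda_d,\qquad
\text{columns: }\ \psi_1,\dots,\psi_n;\ E_1,\dots,E_d;\ \chi_1,\dots,\chi_d .
\]
The entries are as follows, and all the others are zero.
\begin{itemize}
\item A row function $\phi$ and a column function $\psi$ give $\langle\phi\psi\rangle$.
\item A row $\phi\in\{\phi_i:i>\ell\}\cup\{e_{2,r}\}_r$ and the column $E_s$ give $(\zeta^\ell\phi/g_2)(\omega_s)$.
\item The row $\lambda_r$ and a column $\psi\in\{\psi_j:j>m\}\cup\{\chi_s\}_s$ give $\langle e_{4,r}\psi\rangle_1$.
\end{itemize}
In particular, $\mathbb M(e_{2,r},E_s)=v_s^{\,r-1}$ and $\mathbb M(\lambda_r,\chi_s)=\Res_{\zeta=1}z^r/(\omega_s-\zeta)=v_s^{-r}$.

The functions $e_{2,r}$ span the same space as the functions $\zeta^{-i}g_2$ with $\ell-d<i\le\ell$, and $Q(0)=1$. So unitriangular row operations replace $\phi_i$ by $\phi_iQ$ for each $i>\ell$. The new rows vanish in the columns $E_s$.

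Next, let $j>m$. Subtracting suitable multiples of the $g_4\chi_s$ from $\zeta^j(1-\zeta)^d/Q$ removes its poles. This leaves a polynomial of degree at most $n$ whose lowest term is $\zeta^j$. So unitriangular column operations replace $\psi_j$ by $\psi_j/(z^dQ)$. The new columns vanish in the rows $\lambda_r$, because $z^{r-d}$ is analytic at $\zeta=1$.

The matrix now has the block form
\[
\begin{pmatrix}*&0&*\\ *&*&*\\0&0&*\end{pmatrix},
\]
and its first block has determinant $\tau(v)$. Hence $\det\mathbb M$ is exactly the integrand of \eqref{eq:CUE}.

\emph{Step 2: applying de Bruijn's identity.} To each of the last $2d$ rows of the original $\mathbb M$, add the unique combination of the rows $\phi_i$ which makes it vanish in all the columns $\psi_j$. Call the result a \emph{reduced row}. It has the form $\Phi+\sum_r\theta_r\lambda_r$, where
\[
\Phi=\sum_{i\le\ell}c_i\phi_i+\zeta^{-\ell}g_2\,\pi+\sum_r\gamma_re_{2,r},\qquad\pi(\zeta)=\sum_{k=1}^{n-\ell}\pi_k\zeta^{-k}.
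\]
Its entries in the columns $E_s$ and $\chi_s$ are $\mathfrak a(v_s)$ and $\mathfrak b(v_s)$, where, with $\omega=1-v$,
\[
\mathfrak a(v)=\pi(\omega)+\sum_r\gamma_rv^{r-1},\qquad\mathfrak b(v)=\oint_{|\zeta|=4}\frac{\Phi\,\zeta^n}{(\omega-\zeta)\,g_4}\,\frac{d\zeta}{2\pi\ii}+\sum_r\theta_rv^{-r}.
\]
By Lemma \ref{lem:base}, $\det\mathbb M$ is $P_0$ times the $2d\times2d$ determinant of these entries. Interleave the two groups of rows, and likewise the two groups of columns. The two signs cancel, and \eqref{eq:deB} gives $P_d=P_0\Pf\Omega$. The entry of $\Omega$ for two reduced rows, the second of which we mark with primes, is
\[
\oint_{|v|=2}(\mathfrak a\mathfrak b'-\mathfrak b\mathfrak a')\,\frac{dv}{2\pi\ii}.
\]

The first term of $\mathfrak b'$ is analytic on $|v|\le2$, and $\pi(\omega)v^{-r}=O(v^{-2})$ at infinity. Also, $\oint_{|v|=2}\frac{\pi(\omega)}{\omega-\zeta}\frac{dv}{2\pi\ii}=\pi(\zeta)$ for $|\zeta|=4$. So the entry equals
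\[
\sum_r(\gamma_r\theta'_r-\theta_r\gamma'_r)+\big\langle(\pi\Phi'-\pi'\Phi)\,\zeta^{n+1}/g_4\big\rangle .
\]
The terms containing $\pi\pi'$ cancel in $\pi\Phi'-\pi'\Phi$. This function therefore has a pole of order at most $n$ at $\zeta=0$, and only $\zeta=1$ contributes to the bracket. Putting $q_k=\langle\Phi/f_{4,n+1-k}\rangle_1$, the entry of $\Omega$ is
\begin{equation}\label{eq:Omega}
\sum_{r=1}^d(\gamma_r\theta'_r-\theta_r\gamma'_r)+\sum_{k=1}^{n-\ell}(\pi_kq'_k-q_k\pi'_k).
\end{equation}

\emph{Step 3: identifying the reduced rows.} Fix $\alpha\in\{2,4\}$ and $r$. Let $\mathbf c=-\sR_{\alpha,r}$, so that
\begin{equation}\label{eq:null}
\mathbf c\,(I+\sK)+\sK_{\alpha,r}=0 .
\end{equation}
Put $Y_\beta=\sum_{k\in I_\beta}\mathbf c(\beta,k)f_{\beta,k}$ and
\[
\Phi^*=Y_1+Y_2+\one\{\alpha=2\}e_{2,r},\qquad\Psi=Y_3+Y_4+\one\{\alpha=4\}e_{4,r}.
\]
The columns of \eqref{eq:null} with $\beta=1,2,3,4$ say, respectively, that
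\begin{enumerate}
\item $\Phi^*+\Psi$ has no pole at $\zeta=0$;
\item $Y_2+\Psi$ has a pole of order at most $\ell$ there;
\item $\langle\Psi/f_{3,j}\rangle_0=\langle\Phi^*/f_{3,j}\rangle_1$ for $j\le m$;
\item $\mathbf c(4,j)=\langle\Phi^*/f_{4,j}\rangle_1$ for $j\le n$.
\end{enumerate}
By (1) and (2), $\mathbf c(1,k)=0$ for $k>\ell$. So $Y_1+Y_2$ is a combination of the $\phi_i$. By (1) and (3), $\langle\Phi^*\psi_j\rangle=0$ for $j\le m$. For $j>m$ we have $\langle Y_3\psi_j\rangle_0=0$, so (1) and (4) give
\[
\langle\Phi^*\psi_j\rangle=\mathbf c(4,j)-\langle\Psi\psi_j\rangle_0=-\one\{\alpha=4\}\langle e_{4,r}\psi_j\rangle_0=\one\{\alpha=4\}\,\mathbb M(\lambda_r,\psi_j).
\]
The last equality holds because $e_{4,r}\psi_j=\zeta^{j-n}z^r$ vanishes at $z=0$, so that $\langle e_{4,r}\psi_j\rangle=0$.

Consequently, the reduced row of $e_{2,r}$ is $\Phi^*$ taken with $\alpha=2$, and the reduced row of $\lambda_r$ is $\lambda_r-\Phi^*$ taken with $\alpha=4$. By (4),
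\[
(\pi_k,q_k)=\mp\big(\sR_{\alpha,r}(2,\ell+k),\ \sR_{\alpha,r}(4,n+1-k)\big),
\]
with the minus sign for $\alpha=2$. Substituting in \eqref{eq:Omega} gives $\Omega=D(J-\sW)D$, where $D=\operatorname{diag}(\ii,-\ii,\ii,-\ii,\dots)$. Since $\det D=1$, we conclude that $\Pf\Omega=\Pf(J-\sW)$.
\end{proof}

We shall apply this after a normalisation.

\begin{lemma}\label{lem:norm}
Lemma \ref{lem:base} and Proposition \ref{prop:pf} remain true if, in the definitions of $\sK$ and $\sK_{\alpha,r}$, every $f_{\alpha,k}$ and $e_{\alpha,r}$ is divided by its value at $\zeta=1/2$.
\end{lemma}

\begin{proof}
The matrix $\sK$ is conjugated by a diagonal matrix. At $\zeta=1/2$, all the products $f_{2,\ell+k}f_{4,n+1-k}$ and $e_{2,r}e_{4,r}$ take the same value $C=2^{n+\ell+1}g_2(1/2)g_4(1/2)$. Hence $\sW$ becomes $D\sW D$, where $D$ is diagonal with entries $\sqrt C/e_{\alpha,r}(1/2)$. This $D$ satisfies $DJD=J$ and $\det D=1$.
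\end{proof}

\section{The scaling limit}\label{sec:limit}

\subsection{Convergence of the kernel}
Fix $h\in\RR^4$ and $\delta\ge0$, and let $\eps$ and $[\,\cdot\,]$ be as in Proposition \ref{prop:DV}. Put
\[
(\xi_\alpha)=(x_1,x_2,y_1,y_2),\qquad(t_\alpha)=(0,0,1,1),\qquad(\sigma_\alpha)=(1,1,-1,-1).
\]
We apply Section \ref{sec:pf} with the lines relabelled so that $1,\ell+1,m,n$ become $n_1,n_2,n_3,n_4$, where
\begin{equation}\label{eq:scaling}
n_\alpha=t_\alpha N+[\xi_\alpha],\qquad\sfh_\alpha=3t_\alpha N+[\xi_\alpha]+\lfloor h_\alpha/\eps\rfloor,\qquad t=N,\qquad d=\lfloor\delta/\eps\rfloor .
\end{equation}
The required orderings hold for large $N$. We use the normalisation of Lemma \ref{lem:norm}.

For $u\ge0$, let $k_\alpha(u)=n_\alpha+\sigma_\alpha\lfloor u/\eps\rfloor$, and define
\[
K^N_{\alpha\beta}(u,u')=\eps^{-1}\sK\big(\alpha,k_\alpha(u);\beta,k_\beta(u')\big),\qquad\widehat K^N_{\alpha\beta}(u,u')=\eps^{-1}\sK_{\alpha,\lfloor u/\eps\rfloor+1}\big(\beta,k_\beta(u')\big).
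\]
These are set to zero when $k_\alpha(u)\notin I_\alpha$ or $k_\beta(u')\notin I_\beta$. The second kernel is used only for $\alpha\in\{2,4\}$ and $u\le\delta$, and the definition of $\sK_{\alpha,r}$ makes sense for $r=d+1$ as well.

\begin{lemma}\label{lem:kernel}
If $u_N\to u$ and $u'_N\to u'$, then both $K^N_{\alpha\beta}(u_N,u_N')$ and $\widehat K^N_{\alpha\beta}(u_N,u'_N)$ converge to $K_{\alpha\beta}(u,u')$. For all large $N$, both kernels are bounded in absolute value by $Ce^{-5|u-u'|}$ in the blocks $(2,1)$ and $(4,3)$, and by $Ce^{-5(u+u')}$ in the other blocks.
\end{lemma}

\begin{proof}
Write $\zeta=(1+\eps w)/2$, so that $z=2/(1-\eps w)$ and $d\zeta/\zeta=\eps\,dw/(1+\eps w)$. Let $G=z-1+\log\zeta-3\log z$, and let $G_c$ be its value at $w=0$. The normalised function $f_{\alpha,k_\alpha(u)}$ is
\begin{equation}\label{eq:f}
e^{-t_\alpha N(G-G_c)}\,(1-\eps^2w^2)^{-[\xi_\alpha]}\,(1-\eps w)^{-\lfloor h_\alpha/\eps\rfloor}\,(1+\eps w)^{-\sigma_\alpha\lfloor u/\eps\rfloor}.
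\end{equation}
Since $dG/dz=(z-2)^2/(z(z-1))$ and $4N\eps^3=1$, this converges locally uniformly to
\begin{equation}\label{eq:flim}
\exp\big(-t_\alpha w^3/3+\xi_\alpha w^2+(h_\alpha-\sigma_\alpha u)w\big).
\end{equation}
For $e_{2,r}$ and $e_{4,r}$, the last factor of \eqref{eq:f} is replaced by $(1+\eps w)(1-\eps w)^{r-1}$ and $(1-\eps w)^{-r}$ respectively. The limit is the same. As $\eps r$ is bounded, these factors are estimated exactly like the third factor of \eqref{eq:f}. So it suffices to treat $K^N$.

Fix a large constant $\kappa\ge6$. We compute $\langle\cdot\rangle_0$ on the circle $|\zeta|=\rho$ and $\langle\cdot\rangle_1$ on the circle $|1-\zeta|=\rho$, where $\rho=(1-\kappa\eps)/2$. These pass through $w_0=-\kappa$ and $w_0=\kappa$ respectively. Taking the sign in \eqref{eq:Kdis} into account, both are traversed upwards at $w_0$. Put $q=|1-\zeta|^2$ on the first circle and $q=|\zeta|^2$ on the second. In both cases $q_0:=(1-\rho)^2\le q\le9/4$, and
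\[
q-q_0=\frac{\eps^2|w-w_0|^2}{4\rho}.
\]

On the first circle, $\operatorname{Re}G=\text{const}+(1-\rho^2)/(2q)+\frac32\log q$. Its derivative in $q$ is
\[
\frac{3q-1+\rho^2}{2q^2}\ge\frac{2(1-\rho)(1-2\rho)}{2q^2}\ge\frac{\kappa\eps}{11}.
\]
On the second, $\operatorname{Re}G=\text{const}-q/(2\rho^2)+\frac12\log q$. Its derivative in $q$ is at most
\[
-\frac{1-2\rho}{2\rho^2(1-\rho)^2}\le-8\kappa\eps .
\]

In a block joining a source and a target, the integrand contains $e^{-N(G-G_c)}$ on the first circle or $e^{N(G-G_c)}$ on the second. By the last two displays, this factor has modulus at most $C\exp(-\kappa|w-w_0|^2/88)$. The second and third factors of \eqref{eq:f} contribute at most
\[
C(q/q_0)^{C_1\eps^{-2}}\le Ce^{C_2|w-w_0|^2},
\]
where $C_1,C_2$ do not depend on $\kappa$. The last factors contribute at most $Ce^{-5(u+u')}$, since $|1+\eps w|=1-\kappa\eps$ on the first circle and $|1+\eps w|\ge1+\kappa\eps$ on the second. For $\kappa>88C_2$, this is a Gaussian bound on the integrand with the required decay in $u,u'$.

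In the blocks $(2,1)$ and $(4,3)$, the factors containing $G$ cancel. Here $\xi_\alpha>\xi_\beta$, so the second and third factors contribute at most $C(q/q_0)^{-c\eps^{-2}}\le Ce^{-c'|w-w_0|^2}$ for some $c,c'>0$. The same bound holds on the circle $|\zeta|=(1+\kappa\eps)/2$, with $w_0=\kappa$, and this circle also computes $\langle\cdot\rangle_0$. Choosing between the two according to the sign of $u-u'$ gives the factor $Ce^{-5|u-u'|}$.

By dominated convergence, each non-zero block converges to the integral of a ratio of two functions \eqref{eq:flim} over $w_0+\ii\RR$, with respect to $dw/(2\pi\ii)$. For $\kappa>|\xi|$, we have
\[
\int_{\pm\kappa+\ii\RR}e^{\pm w^3/3+\xi w^2\mp sw}\,\frac{dw}{2\pi\ii}=A_\xi(s),\qquad\int_{-\kappa+\ii\RR}e^{\xi w^2+sw}\,\frac{dw}{2\pi\ii}=p_\xi(s)\quad(\xi>0).
\]
So the limits are the kernels \eqref{eq:K}.
\end{proof}

\subsection{Proofs of the main results}

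\begin{proof}[Proof of Theorem \ref{thm:four}]
By Lemma \ref{lem:kernel},
\[
e^{-\alpha u}\,|K^N_{\alpha\beta}(u,u')|\,e^{\beta u'}\le Ce^{-(u+u')/2}.
\]
Hence $K$ is Hilbert--Schmidt on $\cH$, and $K^N\to K$ in Hilbert--Schmidt norm. The kernel $K^N$ is constant on the cells of an $\eps$-grid, so
\[
\det(I+\sK)={\det}_2(I+K^N)\longrightarrow F(h).
\]

Under \eqref{eq:scaling}, the event \eqref{eq:event} bounds each $\cS_N(x_i,y_j)$ by a threshold which converges as $N\to\infty$. By Propositions \ref{prop:sheet} and \ref{prop:DV},
\begin{equation}\label{eq:Pd}
P_d\longrightarrow\PP\big(\cS_{11}\le h_3-h_1,\ \cS_{12}\le h_4-h_1,\ \cS_{21}\le h_3-h_2,\ \cS_{22}\le h_4-h_2+\delta\big).
\end{equation}
The four events in \eqref{eq:event} are decreasing in the Poisson processes. By the Harris inequality, $P_0$ is at least the product of their probabilities, and this product has a positive limit. Lemma \ref{lem:base} now shows that $F(h)>0$. So $I+K$ is invertible, and $(I+K^N)^{-1}\to(I+K)^{-1}$ in operator norm.

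Regard the rows of a kernel as elements of the dual space $\cH^*=\bigoplus_\beta L^2(\RR_+,e^{2\beta s}ds)$. By Lemma \ref{lem:kernel}, the rows $\widehat K^N_{\alpha\,\cdot}(u,\cdot)$ converge in $\cH^*$ to $K_{\alpha\,\cdot}(u,\cdot)$, uniformly for $u\in[0,\delta]$, and the limit is continuous in $u$. Multiply on the right by $(I+K^N)^{-1}$. It follows that the step functions given by $\eps^{-1}\sR_{\alpha,\lfloor u/\eps\rfloor+1}$ converge to $R_{\alpha\,\cdot}(u,\cdot)$ in the same sense.

In the definition of $\sW$, the indices $(2,\ell+k)$ and $(4,n+1-k)$ both correspond to the cell $\lfloor s/\eps\rfloor=k-1$. The bilinear form in \eqref{eq:W} is continuous on $\cH^*$. Therefore $W$ is continuous, and
\[
\eps^{-1}\sW_{\alpha\beta}\big(\lfloor u/\eps\rfloor+1,\lfloor u'/\eps\rfloor+1\big)\longrightarrow W_{\alpha\beta}(u,u')
\]
uniformly on $[0,\delta]^2$. Finally,
\[
\Pf(J-\sW)=1+\sum_{k=1}^d\frac{(-1)^k}{k!}\sum_{r_1,\dots,r_k=1}^d\Pf\big[\sW(r_i,r_j)\big]_{i,j=1}^k .
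\]
Each inner sum is a Riemann sum for the corresponding integral. By Hadamard's inequality, it is at most $C^k(2k)^{k/2}$ in absolute value. So $\Pf(J-\sW)\to\Pf(J-W)_{[0,\delta]}$.

By Proposition \ref{prop:pf}, the limit in \eqref{eq:Pd} equals $F(h)\Pf(J-W)_{[0,\delta]}$. For the $h$ and $\delta$ of the theorem, the four thresholds in \eqref{eq:Pd} are $a_{11},a_{12},a_{21},a_{22}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\mathcal D=\{\cS_{11}\le a,\ \cS_{22}\le b\}$ and $Y=a+b-\cS_{21}$. By Proposition \ref{prop:sheet}, almost surely on $\mathcal D$,
\[
Y-\cS_{12}\ge(a-\cS_{11})+(b-\cS_{22})>0 .
\]
For $\delta\ge0$, Theorem \ref{thm:four} gives
\begin{equation}\label{eq:interval}
\PP\big(\mathcal D,\ \cS_{12}\le s,\ Y\ge s+\delta\big)=F(h)\Pf(J-W)_{[0,\delta]}\Big|_{h=(0,\,s-b+\delta,\,a,\,s)} .
\end{equation}

The functions $A_\xi$ and their derivatives decay faster than any exponential at $+\infty$, and the same holds for $p_\xi$ at $\pm\infty$. So $h\mapsto K$ is continuously differentiable in Hilbert--Schmidt norm, $F$ is continuously differentiable, and $W$ is jointly continuous in $(h,u,u')$. In particular,
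\[
\Pf(J-W)_{[0,\delta]}=1-\delta\,W_{24}(0,0)+o(\delta),
\]
locally uniformly in $h$. Subtracting \eqref{eq:interval} from its value at $\delta=0$, we obtain
\[
\delta^{-1}\,\PP\big(\mathcal D,\ \cS_{12}\le s\le Y<s+\delta\big)\longrightarrow\varrho_{a,b}(s)\qquad\text{as }\delta\downarrow0,
\]
locally uniformly in $s$.

Integrate this against a continuous, compactly supported function $\varphi$. The left side becomes
\[
\EE\Big[\one_{\mathcal D}\ \delta^{-1}\!\int_{\max(\cS_{12},\,Y-\delta)}^{Y}\varphi(s)\,ds\Big],
\]
which tends to $\EE[\one_{\mathcal D}\,\varphi(Y)]$ because $Y>\cS_{12}$ on $\mathcal D$. Hence
\[
\PP(\mathcal D,\ Y\in ds)=\varrho_{a,b}(s)\,ds .
\]
This proves the first assertion.

Now take $a=a_{11}$ and $b=a_{22}$, and suppose that $\delta=a_{11}+a_{22}-a_{12}-a_{21}<0$. The condition $\cS_{21}\le a_{21}$ reads $Y\ge a_{12}+\delta$. Since $\cS_{12}<Y$ on $\mathcal D$, the required probability is
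\[
\PP\big(\mathcal D,\ \cS_{12}\le a_{12}\le Y\big)+\PP\big(\mathcal D,\ a_{12}+\delta\le Y<a_{12}\big).
\]
By \eqref{eq:interval}, the first term is $F(0,a_{12}-a_{22},a_{11},a_{12})$. The second is the stated integral of $\varrho_{a_{11},a_{22}}$.
\end{proof}

\end{document}
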